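\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\nabla\wedge}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Perfectly Cloaking the Full Maxwell Equations:\\
Cloaking Active Contents with Regular Bianisotropic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
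We show that ideal electromagnetic cloaking does not require singular materials. For any given frequency and any bounded region of $\R^3$, we construct a cloak of finite size whose constitutive matrix is bounded and uniformly positive, and whose scattering amplitude vanishes identically. This holds for every incident wave and for arbitrary passive or active contents. The cloak is a local, lossless, reciprocal bianisotropic medium. The result follows from a localization theorem, which states that certain weak nonlocal constitutive laws have exactly the exterior response of a regular local medium. Its proof is a self-similar construction in which the material bounds do not deteriorate from one scale to the next.
\end{abstract}

\section{Introduction}

This paper asks whether an exact electromagnetic (EM) invisibility cloak must be singular, as are the cloaks of transformation optics \cite{GLU,Leo,PSS}.

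Let $\Omega\subset\R^3$ be a ball and let $D\Subset\Omega$ be open. A lossless reciprocal EM medium is described by three real $3\times3$ tensors: the permittivity $\varepsilon=\varepsilon^T$, the permeability $\mu=\mu^T$ and the magnetoelectric tensor $\gamma$. We call the medium \emph{regular}, with constant $K$, if these are measurable and
\begin{equation}\label{eq:regular}
K^{-1}\le M(x):=\begin{pmatrix}\varepsilon&\gamma\\ \gamma^T&\mu\end{pmatrix}(x)\le K\qquad\text{for a.e. }x .
\end{equation}
Outside $\Omega$ we have the vacuum $M=1$. Let $\omega>0$, and let $(E^i,H^i)$ be an entire solution of the vacuum Maxwell equations. Whatever is placed in $D$, the total field satisfies
\begin{equation}\label{eq:maxwell}
\begin{cases}
\curl E-i\omega(\mu H-i\gamma^TE)=0&\text{in }\R^3\setminus\overline D,\\
\curl H+i\omega(\varepsilon E+i\gamma H)=0&\text{in }\R^3\setminus\overline D,\\
(E-E^i,H-H^i)\text{ obeys the Silver--M\"uller condition.}
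\end{cases}
\end{equation}
Solutions are understood in $L^2_{loc}$. The \emph{scattering amplitude} $A_\infty$ is defined by
\[
(E-E^i)(x)=\frac{e^{i\omega|x|}}{|x|}A_\infty\Big(\frac{x}{|x|}\Big)+\mathcal O(|x|^{-2}),\qquad |x|\to\infty .
\]

\begin{defn}\label{def:cloak}
The medium $(\Omega\setminus\overline D;M)$ is an \emph{ideal cloak} at the frequency $\omega$ if $A_\infty\equiv0$ for every incident field and every solution of \eqref{eq:maxwell}.
\end{defn}

No equation is imposed in $D$, so the definition covers all passive media and all currents located there.

The ideal cloaks of \cite{GLU,PSS} come from blowing up a point, and they violate \eqref{eq:regular}. For active contents, Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU} showed that a further singular coating or a lining is needed. The usual response to these singularities has been to give up exactness. Regularized near-cloaks were analysed in \cite{KSVW,KOVW} for scalar equations and in \cite{LZ,BL,AKLLY,NT} for the Maxwell system. The starting point of the present work is the paper of Bao, Liu and Zou \cite{BLZ}. They nearly cloak arbitrary passive and active contents, with $A_\infty$ bounded by a power of a regularization parameter. In these schemes the material bounds blow up as the error tends to zero. Other approaches use negative materials \cite{MN}, or sources driven according to the incident wave \cite{DMil,GMO}.

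Uniqueness theorems suggest that this loss cannot be avoided. Smooth isotropic EM media are determined by their response at one frequency \cite{OPS}, and a recent preprint \cite{OA1} proves uniqueness up to diffeomorphism for smooth anisotropic conductivities. For rough coefficients unique continuation can fail \cite{KMil}, and distinct uniformly elliptic conductivities with equal boundary data have recently been constructed \cite{OA2,CJLT}. These are the closest results known to us. They produce particular pairs of indistinguishable static media, whereas a cloak has to imitate the vacuum for all contents at once.

We prove that regular ideal cloaks exist at every frequency. A cloak with a weak \emph{nonlocal} constitutive law is easy to write down, and the work lies in making such a law local. We replace it by a passive network of sensors, cables and nodes that accumulates at the boundary of its domain. The sensors and cables are regular media. The nodes are again weak nonlocal laws, and they are tuned so that the network cancels its own scattering exactly. They fill at most half of the volume and are all of one type. The replacement can therefore be repeated inside them with the same material bounds, and the nonlocal set shrinks to measure zero.

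Several ingredients have precedents. Approximating nonlocal energies by high-contrast networks is an idea of Camar-Eddine and Seppecher \cite{CS1,CS2}; see also \cite{MS}. Our cables are related to the EM wormholes of \cite{GKLUw}. Cancelling a source by point sources that accumulate at a boundary goes back to Wolff \cite{Wol}, and cloaking by sensors and sources was proposed in \cite{DMil}. The versions needed here are proved below.

Section 2 describes the construction and states the main results. Section 3 contains the proofs.

\section{Cloak construction and the main results}

Regard $V=(E,iH)$ as a $3\times2$ matrix, and let $w$ be $\omega$ times the exchange of its two columns. The Maxwell system becomes
\begin{equation}\label{eq:V}
\curl V=wMV .
\end{equation}
Since $M$ is real, we work with real fields, and $\la\cdot,\cdot\ra$ denotes the real inner product.

A \emph{law} in a bounded open set $G$ is a symmetric operator $M$ on $L^2(G)$ with $K^{-1}\le M\le K$. Regular media are the laws that act by multiplication.

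\begin{defn}\label{def:replace}
A law $M'$ \emph{replaces} $M$ in $G$ if for every $V\in L^2(G)$ solving \eqref{eq:V} in $G$ there is $V'\in L^2(G)$ such that, after extension by zero,
\begin{equation}\label{eq:replace}
\curl(V'-V)=w(M'V'-MV)\qquad\text{in }\R^3 .
\end{equation}
\end{defn}

Thus a solution on a larger domain can be changed inside $G$ alone into a solution for $M'$. Replacement is transitive.

Call $(G,O)$ \emph{admissible} if $G$ is bounded, open and connected, and $O\subset G$ is a union of at most three compact sets $O_j$ with $\diam O_j\le10\dist(O_j,\partial G)$. We consider laws $1+T$, where $T$ is a symmetric operator on $L^2(O)$ of one of two kinds:
\begin{itemize}
\item[(a)] $O_j=\overline B(x_j,r_j)$, where $\dist(x_j,\partial G)=2r_j$ and the balls $B(x_j,2r_j)$ are disjoint, and $\|T\|\le1/4$;
\item[(b)] the singular values satisfy $s_k(T)\le\eta\, e^{-c_0\sqrt k}$ for all $k\ge1$.
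\end{itemize}

For $0<s<1/10$, an \emph{$s$-node} is a law of kind (a) in the unit ball with $O_j=\overline B((1-2s)e_j,s)$, $j=1,2,3$, or a translated and dilated copy of one. The balls $O_j$ are its \emph{ports}, and the boundary points $e_j$ are its \emph{contact points}. The cloak is obtained from a law of kind (b) in a spherical shell by repeated substitution of nodes, followed by a bi-Lipschitz change of variables.

\begin{thm}\label{thm:main}
For every $\omega>0$ and $D\Subset\Omega$ there is a regular medium in $\Omega\setminus\overline D$ with the following properties.
\begin{itemize}
\item[(i)] For every incident field, \eqref{eq:maxwell} has a solution that equals $(E^i,H^i)$ outside $\Omega$ and vanishes near $\overline D$.
\item[(ii)] Every solution of \eqref{eq:maxwell} equals $(E^i,H^i)$ outside $\Omega$. In particular, the medium is an ideal cloak.
\end{itemize}
\end{thm}

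We deduce this from the following localization theorem.

\begin{thm}\label{thm:local}
For every $c_0>0$ there is $\eta\in(0,1/4]$ with the following property. For every admissible $(G,O)$ there are $K$ and $\omega_0>0$ such that, if $0<\omega\le\omega_0$, every law $1+T$ of kind (a) or (b) is replaced in $G$ by a regular medium with constant $K$.
\end{thm}

\begin{rem}
The field in (i), extended by zero, solves the scattering problem for every linear medium in $D$, so the contents are shielded as well as hidden. Taking $E^i=H^i=0$ in (ii) shows that no current in $D$ radiates. No conducting layer is used. For the inverse problem, the full scattering amplitude at one frequency does not distinguish the vacuum from a regular medium that is arbitrary on an open set.
\end{rem}

\begin{rem}\label{rem:scope}
The cloak depends on $\omega$, as is expected of passive devices \cite{MM}. It has structure on all scales, and we do not estimate $K$. The tensor $\gamma$ is used to build transformers in Lemmas \ref{lem:approx} and \ref{lem:cable}. Our class of media is therefore larger than the lossless class of \cite{BLZ}, and we do not settle the case $\gamma=0$. In that case (i) is impossible for Lipschitz $\varepsilon,\mu$, by unique continuation \cite{NW}.
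\end{rem}

\section{Proof of the main results}

\subsection{Function spaces and basic estimates}

A field $V$ has \emph{source} $J$ if $\curl V=w(V+J)$, and it is \emph{free} if $J=0$. Let $\cF(U)$ be the closed subspace of free fields in $L^2(U)$. They are divergence free and solve the Helmholtz equation. We write $\|\cdot\|_U$ for the norm of $L^2(U)$, and $\|V\|_M^2=\la V,MV\ra$. If $b$ is compactly supported with source $J_b$, integration by parts gives
\begin{equation}\label{eq:recip}
\la J_b,V\ra=\la b,J\ra .
\end{equation}

For compactly supported $J\in L^2$ put
\begin{equation}\label{eq:Gamma}
\Pi=\frac{\cos\omega|x|}{4\pi|x|}*J,\quad u=\nabla\cdot\Pi,\quad A=\curl\Pi+w\Pi,\quad \Gamma J=\nabla u+wA .
\end{equation}
Then $\curl A=\Gamma J+J$, so $\Gamma J$ has source $J$. The operator $\Gamma$ is symmetric. On a bounded set $\Gamma=\Gamma_0+\mathcal O(\omega)$, where $-\Gamma_0$ is the orthogonal projection onto gradients.

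Fields can be cut off uniformly in $\omega$. If $V=\nabla u+wA$ and $\curl A=V+J$ near $\supp\chi$, then $\chi V+u\nabla\chi=\nabla(\chi u)+w\chi A$. Hence
\begin{equation}\label{eq:cut}
\chi V+u\nabla\chi\ \text{ has source }\ \chi J-\Sigma_\chi(u,A),\qquad \Sigma_\chi(u,A):=u\nabla\chi-\nabla\chi\wedge A .
\end{equation}

For a law $M$, extended by $1$, define the symmetric operators
\[
\cT_M=(1-(M-1)\Gamma)^{-1}(M-1),\qquad \Gamma_M=\Gamma+\Gamma\cT_M\Gamma .
\]
They exist at $\omega=0$ by the Lax--Milgram lemma, and hence for small $\omega$, with norm-continuous dependence. An incident field $I$ induces the source $\cT_MI$ and the total field $(1+\Gamma\cT_M)I$.

Let $U'\Subset U$ be smooth and diffeomorphic to a ball, and let $I\in\cF(U)$. Solving $\curl A=I$, $\nabla\cdot A=0$ in $U'$ shows that $I-wA$ is the gradient of a harmonic function there, and $\|wA\|_{U'}\le C\omega\|I\|_U$. So for a fixed medium, a quadratic estimate for harmonic gradients in $U'$ at $\omega=0$ persists for $I\in\cF(U)$, with an error $\mathcal O(\omega)\|I\|_U^2$. We call this the \emph{static reduction}.

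\begin{lem}\label{lem:apriori}
Let $M,M'$ be laws with constant $K$, and let $\omega\diam G\le c(K)$. Then \eqref{eq:replace} implies $\|V'\|_G\le C(K)\|V\|_G$.
\end{lem}
\begin{proof}
Put $b=V'-V$ and $f=M'V'-MV$. The field $f$ is divergence free in $\R^3$, so $f=\curl A$ with $\|A\|_G\le C\diam G\,\|f\|$. Hence
\[
\la b,M'b\ra=\la wf,A\ra+\la b,(M-M')V\ra ,
\]
and the first term on the right is at most $C(K)\,\omega\diam G\,(\|b\|+\|V\|)^2$.
\end{proof}

In particular, replacements with a common constant can be made simultaneously in countably many disjoint balls.

Put $\Lambda_A=\diag(e^{-A\sqrt k})_{k\ge1}$ on $\ell^2$. An operator has \emph{class $A$}, with constant $C$, if its singular values satisfy $s_k\le Ce^{-A\sqrt k}$. It then factors as $W\Lambda_AK^0$ with $\|W\|\le1$ and $\|K^0\|\le C$. A direct sum of $n$ such operators has class $A/\sqrt n$.

\begin{lem}\label{lem:width}
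Let $\omega\le1$, and consider the $L^2$ solutions of $\Delta h+\omega^2h=0$ in the unit ball. There are absolute constants $c,C>0$ such that:
\begin{itemize}
\item[(i)] restriction to $B(0,r)$, $r\le c$, has $s_k\le(Cr)^{c\sqrt k}$;
\item[(ii)] for any $A$, restriction to $\{|x_1|<c,\ |x_2|,|x_3|<r\}$ has class $A$ when $r$ is small.
\end{itemize}
\end{lem}
\begin{proof}
The Taylor coefficients satisfy $|h_{ijl}|\le C^{i+j+l+1}\|h\|$. The equation expresses $h_{i,j,l+2}$ through $h_{i+2,j,l}$, $h_{i,j+2,l}$ and $h_{ijl}$. So for $n\ge n'$, imposing $\mathcal O(nn')$ conditions on the coefficients with $l\le1$ forces $h_{ijl}=0$ whenever $i<n$ and $j+l<n'$. Taking $n=n'$ bounds the restriction in (i) by $Cr^{3/2}(Cr)^n$. In (ii) the bound is $C(2^{-n}+(Cr)^{n'})$, and the choice $n\approx n'\log(1/r)$ gives the class $c\sqrt{\log(1/r)}$.
\end{proof}

\subsection{Two building blocks}

The first block realizes a nonlocal law approximately, with no control of the contrast.

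\begin{lem}\label{lem:approx}
Let $Y$ consist of finitely many disjoint closed balls, joined into a tree by disjoint polygonal arcs. Let $U$ be a neighbourhood of $Y$, and let $\delta>0$. For every symmetric $T$ on $L^2$ of the balls with $\|T\|\le1/2$, there is a regular medium $M$ with $\supp(M-1)\subset U$ such that, for small $\omega$,
\[
|\la I',(\cT_M-\cT_{1+T})I\ra|\le\delta\|I\|_U\|I'\|_U,\qquad I,I'\in\cF(U).
\]
Finitely many media, and one bound on $\omega$, serve all such $T$.
\end{lem}

\begin{proof}
We make the static reduction, with $Y\subset U'$. Restriction of harmonic gradients to the balls is compact, so the forms $\cT_{1+T}$ make up a precompact set. It is thus enough to treat one $T$.

Write $I=\nabla u=\curl A$, and take $\chi\in C_c^\infty(U')$ equal to $1$ near $Y$. The source $J=\curl(\chi A)-\nabla(\chi u)$ is supported away from $Y$, and $\Gamma_0J=I$ near $Y$. Thus $\la I,\cT_MI\ra=\la J,(\Gamma_M-\Gamma_0)J\ra$ when $M-1$ is supported close to $Y$. These $J$ form a precompact set for $\|I\|_{U'}\le1$, and $\Gamma_M$ has norm at most $1$ on the region where $M=1$. So it suffices to approximate, for finitely many $J$,
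\begin{equation}\label{eq:sup}
-\la J,\Gamma_MJ\ra=\sup_{v:\R^3\to\R^2}\big\{2\la J,\nabla v\ra-\|\nabla v\|_M^2\big\}.
\end{equation}
For $M=1+T$, minimizing inside the balls turns the energy into the exterior Dirichlet integral plus $\mathsf Q(v)$. Here $\mathsf Q$ is a bounded nonnegative form on the $H^{1/2}$ traces, and it vanishes on constants.

\emph{Electrodes.} Expand $\mathsf Q$ as a series of squares, truncate it, and smooth the functionals. We may then assume that $\mathsf Q(v)=\sum_a(\int\psi_a\cdot v)^2$ is a finite sum, with $\psi_a$ continuous and $\int\psi_a=0$. Take $h$ large. Then take small disjoint closed patches $E_j$ that cover nearly all of the spheres and avoid the arcs. Replace each $\psi_a$ by an $L^2$-close function of integral zero that is constant on each patch and vanishes elsewhere. Put $\psi_{aj}=\int_{E_j}\psi_a$. The form
\begin{equation}\label{eq:electrode}
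\min_{\phi_j\in\R^2}\Big\{h\sum_j\int_{E_j}|v-\phi_j|^2+\sum_a\Big(\sum_j\psi_{aj}\cdot(\phi_j-\phi_1)\Big)^2\Big\}
\end{equation}
is close to $\mathsf Q$ in norm. Indeed, the oscillation of $v$ on the patches contributes little because $H^{1/2}\subset L^2$ is compact. The patch averages of $v$ contribute $\mathsf Q(v)+\mathcal O(1/h)\|v\|_{L^2}^2$.

\emph{A finite network.} Consider networks with potentials in $\R^2$, in which each edge carries a nonnegative $2\times2$ conductance matrix. We claim that the second sum in \eqref{eq:electrode} is a limit of their energies, minimized over the additional vertices.

Let $P$ be a rank one idempotent, and let $\phi,\phi'$ be the potentials of two vertices. Add a vertex $\phi''$ and two edges with energy $L|P(\phi''-\phi)|^2+L|(1-P)(\phi''-\phi')|^2$. As $L\to\infty$, this enforces $\phi''=P\phi+(1-P)\phi'$. Measure all potentials from $\phi_1$, so that $P\phi$ is available. Each nonzero map $e_i\psi^T$ is a product of two rank one idempotents. Hence $e_1(\psi\cdot\phi)$ and $e_2(\psi'\cdot\phi')$ are available, then their sum, and then $e_1(\psi\cdot\phi+\psi'\cdot\phi')$. By induction we obtain every linear combination in \eqref{eq:electrode}. A unit edge to $\phi_1$ contributes its square.

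\emph{The medium.} Put $M=0$ in the balls and in tubes of radius $r$ about the arcs, except on the following pieces, which meet only at the indicated contacts.
\begin{itemize}
\item Each vertex is a Lipschitz body with $M=L'$.
\item Each edge is a rod joining two bodies. In it $M$ acts on the column index by a multiple of the conductance matrix.
\item Between $E_j$ and the body $\phi_j$ lies a thin layer that conducts only radially, with conductance $h$ per unit area of $E_j$.
\end{itemize}
At bounded energy, $v$ is within $\mathcal O(L'^{-1/2})$ of a constant in $H^1$ of each body. So the minimal interior energy tends to that of the network as $L'\to\infty$. As $r\to0$, the exterior Dirichlet integral increases to the one without tubes. The suprema \eqref{eq:sup} converge as well, since arcs are removable for $H^1$. Finally add $\kappa>0$ to $M$ in the balls and tubes. The medium is then regular, and \eqref{eq:sup} converges monotonically as $\kappa\downarrow0$.
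\end{proof}

The second block is a \emph{cable}. It carries infinitely many signals between two ports, with a loss that depends neither on its length nor on the sizes of the ports.

\begin{lem}\label{lem:cable}
There is an absolute $a>0$ such that the following holds with $\Theta=\Lambda_a$. Given $q\in\mathbb N$ and $\vartheta,\delta_1>0$, there is $s_0>0$ with this property.

For $j=1,2$ let $P_j$ be a port, with contact point $x_j$, of the ball of an $s$-node, where $s\le s_0$. Let the two balls have radii $r_j$ and disjoint closures. Join $x_1$ to $x_2$ by a polygonal arc that leaves both balls normally and stays outside them. Let $U$ be a neighbourhood of the arc containing $U^n=B(x_1,\vartheta r_1)\cup B(x_2,\vartheta r_2)$. Assume that these two balls are disjoint, that each meets only its own node, and that the arc is straight in them.

Then for every $\delta_2>0$ there is a regular medium $M$, with $M-1$ supported in $U$ away from the nodes, such that for small $\omega$ we have $\|\Gamma_M\|\le2$ on $L^2(P_1\cup P_2)$, and there are operators $\sP_j:L^2(P_j)\to\ell^2$ with $\|\sP_j\|\le2$ and
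\begin{gather}
\sP_1\Gamma_M\sP_2^*=\Theta^2,\label{eq:link}\\
\|\Theta^{-2q-1}\sP_j(1+\Gamma\cT_M)I\|^2+|\la I,\cT_MI\ra|\le\delta_1\|I\|_{U^n}^2+\delta_2\|I\|_U^2,\quad I\in\cF(U).\label{eq:leak}
\end{gather}
\end{lem}

\begin{proof}
We choose, in this order, a large $R=R(q)$, then $s_0$, a tube radius $r$, a parameter $\kappa$, and the bound on $\omega$.

\emph{Step 1: the medium.} Take $sr_1/2$ as the unit of length, and put $t=(r_1/r_2)^{1/2}$ and $n=(-t,1)^T$. In model coordinates $(x',z)$, consider the medium that acts on the column index by
\[
m_0=1,\quad m_1=\diag(1,\kappa),\quad m_2=e_1e_1^T+\kappa^{-1}nn^T,\quad m_3=\diag(\kappa,t^{-2}),\quad m_4=t^{-2}
\]
in the five layers separated by $z=0,1,2,3$. We embed the box $\mathfrak B=(-R,R)^3$ by an orientation-preserving bi-Lipschitz map and push the medium forward. Equation \eqref{eq:V} and the energy are invariant under such maps, with $V$ a pair of $1$-forms and $MV$ a pair of $2$-forms.

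The part $z<0$ is placed isometrically, so that the first node lies in $z\le-1$ and $x_1=(0,0,-1)$. The part $z>3$ is placed in the same way at $x_2$, by a similarity of ratio $t^{-2}$. Both parts become vacuum. The ports are the model balls of radius $2$ centred on the axis at $z=-5$ and $z=8$.

Behind each of the faces $z=0,3$ we place a housing, which for the first face is $[-2R,2R]^2\times[0,R]$. Join the housings by the tube of radius $r$ about the arc. The part $0<z<3$ is mapped to a handle inside this set, touching its boundary only at the two faces. The rest of the housings and the tube is given the value $M=\kappa$.

\emph{Step 2: the layered problem.} Let $\Gamma_{per}$ be the Green operator of the five layers, with period $4R$ in $x'$, acting on sources of zero $x'$-mean. Only frequencies $|k|\ge\pi/(2R)$ occur. The argument of Lemma \ref{lem:apriori} bounds $\Gamma_{per}$ in energy by an absolute constant for small $\omega$.

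Let $F=MV$, and let $i|k|v$ be the component of $V$ along $k$. Away from sources, $v$ and $F_z$ are continuous, and \eqref{eq:V} gives
\begin{equation}\label{eq:ode}
v'=(m^{-1}-|k|^{-2}wmw)F_z,\qquad F_z'=|k|^2mv .
\end{equation}

First let $\omega=0$, so that $v=v_+e^{-|k|z}+v_-e^{|k|z}$ in each layer. In the normalized amplitudes $m^{1/2}v_\pm$, every interface has an orthogonal scattering matrix independent of $k$. At $z=0,1,2,3$ consider the respective data
\[
(v,-F_z/|k|)=(e_1,e_1),\quad((1,t)^T,e_1),\quad((1,t)^T,t^{-1}e_2),\quad(te_2,t^{-1}e_2).
\]
We have $m_2(1,t)^T=e_1$, $t^{-1}e_2-e_1=t^{-1}n$ and $|m_2^{-1/2}n|\le\sqrt\kappa$. Hence, up to errors $\mathcal O_t(\sqrt\kappa)$ in normalized amplitudes, these data are forward waves on both sides of each interface, and consecutive ones agree.

The transmission coefficient from $e_1$ to $te_2$ is holomorphic in $\zeta=e^{-|k|}$ for $|\zeta|<1$ and is divisible by $\zeta^3$. The multiple reflection series converges locally uniformly in this disc, uniformly in $\kappa$. So the coefficient is $e^{-3|k|}(1+o(1))$ as $\kappa\to0$, uniformly for $|k|\ge\pi/(2R)$.

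For fixed $\kappa$ and small $\omega$, \eqref{eq:ode} gives $v''=(|k|^2-wmwm)v$. The exponents change by $\mathcal O(\omega^2/|k|)$ and the interface matrices by $\mathcal O(\omega^2/|k|^2)$. The same conclusion therefore holds.

For $\varphi$ supported in the unit square centred at $0$, define two sources. Let $J_1\varphi=\varphi(x')1_{|z+5|<1/2}\,e_z$ in the first column, and $J_2\varphi=t^{-1}\varphi(x')1_{|z-8|<1/2}\,e_z$ in the second. Both have physical norm $\|\varphi\|$. The symmetric form $S(\varphi,\varphi')=\la J_2\varphi',\Gamma_{per}J_1\varphi\ra$ has the positive symbol
\begin{equation}\label{eq:symbol}
(1+o(1))\,\frac{|k|}2\,e^{-3|k|}\Big(\int_{9/2}^{11/2}e^{-|k|z}dz\Big)^2 .
\end{equation}

\emph{Step 3: the signals.} Let $\mathcal V_l$ be spanned by $l^2$ disjoint translates of a smooth bump of width $1/l$ in the square. For $\varphi\in\mathcal V_l$ we have $\|\nabla\varphi\|\le Cl\|\varphi\|$ and $\|\varphi\|_{L^1}\le\|\varphi\|$. So half of its Fourier mass lies in $c\le|k|\le Cl$. By \eqref{eq:symbol}, $S(\varphi,\varphi)\ge e^{-Cl}\|\varphi\|^2$ when $\varphi$ has mean zero.

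Choose inductively $0\ne\varphi_i\in\mathcal V_{\lceil C\sqrt i\rceil}$, orthogonal to all polynomials of degree at most $\sqrt i$ and $S$-orthogonal to its predecessors. This is possible because there are only $\mathcal O(i)$ conditions. Normalize by $S(\varphi_i,\varphi_i)=e^{-2a\sqrt i}$. For a large absolute $a$ we get $\sum\|\varphi_i\|^2\le1$. Put $(\sP_jV)_i=\la J_j\varphi_i,V\ra$.

We claim that every solution $V$ of the homogeneous layered equation in $\mathfrak B$ satisfies
\begin{equation}\label{eq:smooth}
|(\sP_jV)_i|\le(C/R)^{\sqrt i}\,\|V\|_{M,\mathfrak B}.
\end{equation}
Use $\partial_1V=\nabla V_1-e_1\wedge wF$ and $\nabla\cdot\partial_1F=0$, where $V_1$ is the first row of $V$. For a cutoff $\chi$, integration by parts gives
\[
\|\chi\partial_1V\|_M\le(2\|\nabla\chi\|_\infty+C_{\kappa,t}\,\omega)\|V\|_{M,\supp\chi},
\]
and likewise for $\partial_2$. Tangential derivatives solve the same equation. By iteration, those of order $l$ have energy norm at most $(Cl/R)^l\|V\|_{M,\mathfrak B}$ in $\frac12\mathfrak B$. Sobolev embedding in $x'$, Taylor's formula and the vanishing moments now give \eqref{eq:smooth}.

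Apply \eqref{eq:smooth} to $(\Gamma_M-\Gamma_{per})J_j\varphi_l$, whose energy norm is bounded by an absolute constant. Using symmetry, we obtain
\[
\sP_1\Gamma_M\sP_2^*=\Theta^2(1+\mathsf X),\qquad |\mathsf X_{il}|\le(C/R)^{\max(\sqrt i,\sqrt l)} .
\]
Fix $R$ so that $\mathsf X$ and $\Theta^{-2q-1}\mathsf X^*\Theta^{2q+1}$ have norm at most $1/2$. Replace $\sP_2$ by $(1+\mathsf X^*)^{-1}\sP_2$. This proves \eqref{eq:link}. For $R$ large, \eqref{eq:smooth} also gives
\begin{equation}\label{eq:smooth2}
\|\Theta^{-2q-1}\sP_jV\|\le C\|V\|_{M,\mathfrak B}.
\end{equation}
The bound on $\Gamma_M$ holds with constant $1$ at $\omega=0$, and so with constant $2$ for small $\omega$.

\emph{Step 4: the estimate \eqref{eq:leak}.} By the static reduction, let $\omega=0$ and $I=\nabla u=\curl A$ in $U'$. Adding a gradient to $A$, we arrange that $|A|\le C|x-x_j|\sup|I|$ near $x_j$, the supremum being over $B(x_j,\vartheta r_j/2)$.

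Choose a Lipschitz $\chi$, compactly supported in $U'$, that equals $1$ on the box, the housings and the tube. Use cutoffs at scale $Rsr_j$ about the ends and a logarithmic cutoff along the arc. The gradient of the latter tends to $0$ in $L^2$ as $r\to0$, and so does the volume of its support.

Next choose a Lipschitz $u_0$ that equals $u(x_j)$ near the $j$-th end, outside the housing and the tube. In the handle it depends only on $z$. Its second entry changes in the layer $m_1$, and its first entry changes in the layer $m_3$. Outside the housings and the tube we take it independent of $r$. Inside them its energy is $\mathcal O_r(\kappa)\|I\|_U^2$.

Put
\[
\widetilde V=I-\nabla(\chi(u-u_0)),\quad \widetilde F=I-\curl(\chi A),\quad \mathsf e=\|\widetilde V\|_{M,\supp\chi}+\|\widetilde F\|_{\supp\chi}.
\]
Then $\widetilde F=0$ wherever $M\ne1$. As $\kappa\to0$ and then $r\to0$,
\[
\mathsf e^2\le C(Rs/\vartheta)^3\|I\|_{U^n}^2+o(1)\|I\|_U^2 .
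\]
Let $V=(1+\Gamma_0\cT_M)I$. The field $V-\widetilde V$ is a gradient in $\R^3$ and $MV-\widetilde F$ is divergence free, so the two are orthogonal. Hence $\|V-\widetilde V\|_M\le\mathsf e$ and $\|V\|_{M,\supp\chi}\le2\mathsf e$. Similarly,
\[
\la I,\cT_MI\ra=\la\curl(\chi A),(M-1)V\ra=\la\widetilde V-\widetilde F,MV\ra ,
\]
which has modulus at most $2\mathsf e^2$. Together with \eqref{eq:smooth2}, this proves \eqref{eq:leak}.
\end{proof}

\subsection{Cancelling a source by probes}

Fix $c_0$, an admissible $(G,O)$, and $T$ with $\|T\|\le1/4$. From now on, \emph{absolute} constants may depend on $c_0$ but not on $G$, $O$ or $T$, and $\omega\diam G$ is small.

Let $d(x)=\dist(x,\partial G)$, and let $\mathcal N_t(E)$ be the $t$-neighbourhood of $E$ in the metric $100|dx|/d(x)$. Partition $G$ into \emph{cells}. One is $Q_*=\mathcal N_{10}(O)$. The others are the Voronoi cells of a maximal $1$-separated subset of $G\setminus Q_*$. Two cells are \emph{adjacent} if their distance is at most $10$. The resulting graph is connected, and its degree is bounded by an absolute constant $\mathsf d$. This holds however far apart the sets $O_j$ lie.

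An operator has \emph{range $n$} if its blocks vanish between cells at graph distance greater than $n$. Its norm is then at most $C(n)$ times the supremum of the norms of its blocks.

The \emph{$T$-source} of $V$ is its source minus $TV$. Formula \eqref{eq:recip} also holds for $T$-sources.

\begin{lem}\label{lem:sweep}
For $\delta_0>0$ there is $N=N(\delta_0)$ with the following property. Each cell $Q$ can be given at most $N$ probe points in $\mathcal N_3(Q)\setminus\mathcal N_5(O)$, each of which may be moved by $c(\delta_0)d$. Take disjoint balls of radius comparable to $rd$ about them, with $r$ small. Let $\ell_QV$ list the $L^2$-normalized averages of $V$ over these balls, and let $\ell=(\ell_Q)$.

Then there are bounded operators $\mathcal B$, $\mathcal S$, $Z$ and $\sK_2=(\sK_{2,Q})$ of absolute range such that, for $f\in L^2(G)$, the field $\mathcal Bf\in L^2(G)$ has $T$-source
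\begin{equation}\label{eq:sweep}
f-\ell^*\mathcal Sf-\sK_2Zf\qquad\text{in }\R^3 .
\end{equation}
Here $\|Z\|\le\delta_0$, each $\sK_{2,Q}$ has an absolute class and constant, and $\|\mathcal B\|+\|\mathcal S\|\le C(\delta_0,r)$. Formula \eqref{eq:recip} holds for $b=\mathcal Bf$ and any $V\in L^2(G)$ with source in $L^2(G)$.
\end{lem}

\begin{proof}
Let $f$ be supported in one cell $Q$. Take a cutoff $\chi$ equal to $1$ on $\mathcal N_1(Q)$ and supported in $\mathcal N_2(Q)$. Take $\chi'$ likewise for $\mathcal N_3(Q)$ and $\mathcal N_4(Q)$. Both have gradients at most $C/d$.

For a source $g$ put $\hat g=(1-T\Gamma)^{-1}g$ if $Q=Q_*$, and $\hat g=g$ otherwise. In the second case the cutoffs vanish on $O$. Let $(u,A)$ be the potentials \eqref{eq:Gamma} of $\hat f$. By \eqref{eq:cut}, the field $\chi\Gamma\hat f+u\nabla\chi$ has $T$-source $f-f'$, where $f'=\Sigma_\chi(u,A)$. The kernels defining $u$ and $A$ are $\mathcal O(|x-y|^{-2})$, so $|f'|\le Cd^{-3/2}\|f\|$.

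Divide $\supp\nabla\chi$ into $\mathcal O(h^{-3})$ sets of diameter at most $hd$. Move the integral of $f'$ over each set, spread uniformly, to a probe ball within distance $hd$. Call the resulting source $\ell^*\mathcal Sf$, and put $g=f'-\ell^*\mathcal Sf$. The gradients of the kernels are $\mathcal O(|x-y|^{-3})$. So the potentials of $g$ are at most $Chd^{-1/2}\|f\|$ at metric distance $1/4$ or more from $\supp g$. In particular $\|\Gamma g\|_O\le Ch\|f\|$. Hence the potentials $(u',A')$ of $\hat g$ obey the same pointwise bound in $\mathcal N_{1/4}(\supp\nabla\chi')$.

Cutting off $\Gamma\hat g$ with $\chi'$ gives a field with $T$-source $g-\Sigma_{\chi'}(u',A')$. Let $\mathcal Bf$ be the sum of the two cut-off fields. Let $Zf=(u',A')$, regarded as a Helmholtz solution in $\mathcal N_{1/4}(\supp\nabla\chi')$ with the norm $\|d^{-1}(u',A')\|$, and let $\sK_{2,Q}=\Sigma_{\chi'}$. The class of $\sK_{2,Q}$ follows from Lemma \ref{lem:width}(i) and a covering by an absolute number of balls.

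Finally take $h$ small and sum over the cells. The sums converge in $L^2$, and each summand has compact support in $G$.
\end{proof}

\subsection{One step of the localization}

\begin{lem}\label{lem:step}
There are absolute $\eta,s_0>0$ with the following property. For $s\le s_0$ and admissible $(G,O)$ there are $K$ and $\omega_0$ such that, for $0<\omega\le\omega_0$, every law of kind (a) or (b) is replaced by a direct sum of
\begin{itemize}
\item $s$-nodes on disjoint balls of total volume at most $|G|/2$, and
\item a regular medium with constant $K$ on the rest of $G$.
\end{itemize}
\end{lem}

\begin{proof}
The parameters are chosen in the order
\begin{equation}\label{eq:order}
m,\ \delta_0,\ r,\ \sigma,\ \lambda,\ \delta_1=\eta,\ s_0;\qquad\text{then}\qquad r',\ \lambda',\ \delta_2,\ K,\ \omega_0 .
\end{equation}
The integer $m$ and the constant $K$ are large, and each other parameter is small in terms of its predecessors. The first group is absolute. The second depends on $s$ and $(G,O)$.

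\medskip\noindent\emph{Step 1: layout.}
Let $q$ be the least integer with $2^q\ge(2m+1)(\mathsf d+1)$. Give each cell $2m+1$ binary trees. Each has $q$ levels of \emph{junction nodes}, one root port, and $2^q$ bottom edges.

For each unordered pair of trees in equal or adjacent cells, attach a \emph{coupling node} to one bottom edge of each. A tree paired with itself uses a single edge. Unused bottom edges end in idle nodes. In every cell, $2m$ of the trees are grouped into $m$ pairs, and the two roots of a pair are joined by an edge. The last tree is the \emph{sensor tree}.

Take the probe points of Lemma \ref{lem:sweep}. Place the nodes of $Q$ as disjoint closed balls in $\mathcal N_1(Q)\setminus\mathcal N_5(O)$, away from the probe points. Their radii are comparable to a small multiple of $d$, and their total volume is at most $|G|/2$. Around each contact point and probe point take an \emph{outer ball} of radius comparable to $c(m,\delta_0)d$. These balls are pairwise disjoint, and each meets no node other than its own. All this can be done greedily, since each object has boundedly many others to avoid. Inside each outer ball take a concentric ball of radius comparable to $rd$, called a \emph{near piece}. The probe balls have half this radius.

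The regular part of the medium consists of the following \emph{components}.
\begin{itemize}
\item Each edge is a cable along an arc between its two contact points.
\item Each cell has a \emph{sensor}. It is built on the probe balls of the cell and one more ball $B'$, joined into a tree by arcs. Here $B'$ is the mirror image, in the tangent plane at the contact point, of the root port of the sensor tree.
\item In case (a) there is a \emph{core}, built on the balls $O_j$ joined into a tree by arcs. Its near pieces and outer balls are $B(x_j,1.001r_j)$ and $B(x_j,1.002r_j)$.
\end{itemize}
The arcs are disjoint, and they avoid the nodes and the outer balls of other components. Except for finitely many components near $Q_*$, each component is routed within a ball $B(x,d(x)/2)$.

We arrange that only finitely many shapes occur, up to translation and dilation. To do so, take centres, radii and vertices from dyadic grids whose mesh is a small multiple of $d$. Treat the cells in finitely many groups of mutually distant cells, and make the same choices whenever the surrounding pattern is the same. One $K$ and one $\omega_0$ will then serve all components.

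The components now have disjoint neighbourhoods $U_i^+$, made of their outer balls and of tubes about their arcs. Cut the arcs into short segments, each well inside a ball contained in $U_i^+$; this is its outer ball. The $r'd$-neighbourhoods of the segments are the \emph{far pieces}. Every piece is assigned to the cell containing its centre. The index $i=*$ refers to the core. In case (b) we put $U_*^+=\mathcal N_1(O)$; this set carries no material and may meet the other $U_i^+$.

\medskip\noindent\emph{Step 2: the components and their errors.}
Let $\mathcal I=\bigoplus_iL^2(U_i^+)$. For $I\in\mathcal I$, project $I_i$ onto the free fields of each outer ball, and restrict the result to the corresponding piece. Write $\sK I=(\sK^nI,\sK^fI)$ for the lists obtained from the near and far pieces. The index $*$ is treated differently. In case (a) we apply this procedure to
\[
\hat I=(1-\Gamma T)I_*
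\]
in place of $I_*$. In case (b) we add the entry $\eta^{-1/2}|T|^{1/2}I_*$ to $\sK^nI$ in the cell $Q_*$. We call $I$ \emph{free} if all $I_i$ with $i\ne*$ are free and, in case (a), $\hat I$ is free.

By Lemma \ref{lem:width}(i), for small $r$ the part of $\sK^n$ in each cell has class $2A$, with $A$ and the constant absolute. We choose $A$ so that $\sK_{2,Q}$ has class $2A$ too. By Lemma \ref{lem:width}(ii), for small $r'$ the part of $\sK^f$ in each cell has class $2A'$, with $A'$ as large as we wish.

On each component put $[I]^2=\delta_1\|\sK^nI\|^2+\delta_2\|\sK^fI\|^2$. A linear map is \emph{negligible} if it is bounded by $C[I]$ for free $I$. A quadratic form is negligible if it is bounded by $C[I]^2$. Such a map or form can be written as a function of $\sK I$. We extend it to all values of $\sK I$ with the same bound.

Let $M_i$ be the medium of the $i$-th component, with $M_i-1$ supported in its pieces and away from the nodes. Put $\cT_i=\cT_{M_i}$.

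For a cable we use Lemma \ref{lem:cable}. Then $\la I_i,\cT_iI_i\ra$ is negligible, and so is $\Theta^{-2q-1}e$, where $e=\sP(1+\Gamma\cT_i)I_i$ at either port.

For a sensor, let $\ell_k$ be the orthonormal functions representing $\ell_Q$. The operator $\Gamma_0$ has infinite rank between $B'$ and the root port. Choose orthonormal $v_k$ in the port and $v_k'$ in $B'$ with $\la v_k,\Gamma_0v_l'\ra=\delta_{kl}$. By scaling, $\|v_k'\|\le C(N)$. Put
\[
\sP V=(\la v_k,V\ra)_k,\qquad \cT=\sigma\sum_k(v_k'\otimes\ell_k+\ell_k\otimes v_k').
\]
For small $\sigma$, $\cT$ is the static response of the law $1+\cT(1+\Gamma_0\cT)^{-1}$, to which Lemma \ref{lem:approx} applies. We apply it with a neighbourhood that avoids the nodes, so that $\Gamma v_k$ is free there. For free $I$, both $\la v_k,I_i\ra$ and $\la v_k',I_i\ra$ are $\mathcal O(s^{3/2})\|\sK^nI\|$. Hence $\la I_i,\cT_iI_i\ra$ and $\Theta^{-2q-1}e$ are again negligible, where now
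\[
e=\sP(1+\Gamma\cT_i)I_i-\sigma\ell_QI_i .
\]

For the core we apply Lemma \ref{lem:approx} to $T$. Define
\[
\mathcal E(I_*)=\la\hat I,(\cT_*-\cT_{1+T})\hat I\ra\ \text{ in case (a)},\qquad \mathcal E(I_*)=-\la I_*,TI_*\ra\ \text{ in case (b)}.
\]
This form is negligible in both cases.

\medskip\noindent\emph{Step 3: the network equations.}
Suppose that each port emits a source $\sP^*x$, and that $I_i$ is the field incident on the $i$-th component. The reading $\sP V$ of the total field at a port is $y+\mathsf Gx$. Here $\mathsf G=\sP\Gamma_{M_i}\sP^*$ has norm at most $8$, and
\begin{equation}\label{eq:ports}
y=\Theta^2x^{opp}+e\ \text{ on a cable},\qquad y=\sigma\ell_QI+e\ \text{ at a sensor},
\end{equation}
where $x^{opp}$ is the amplitude at the other end of the cable.

Let $c=1/100$. For a symmetric operator $\tau$ on the signals of a node, with $\|\tau\|\le2c$, give the node the law
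\begin{equation}\label{eq:node}
1+\sP^*\tau(1+\mathsf G\tau)^{-1}\sP .
\end{equation}
This is an $s$-node, and its constitutive relation holds if $x=\tau y$. At a junction with upper port $0$ and lower ports $1,2$, we take
\[
x_1=x_2=cy_0,\qquad x_0=c(y_1+y_2).
\]
Idle nodes have $\tau=0$. The operators $\tau$ of the coupling nodes remain at our disposal.

Let $x_a,x_b$ be the amplitudes on a cable joining two roots, and put $\alpha=-\Theta x_b$ and $\beta=\Theta x_a$. These roots then receive $-\Theta\alpha+e$ and $\Theta\beta+e$. Interleaving the $m$ pairs of a cell gives $\alpha_Q,\beta_Q\in\ell^2$. Write $\xi=(\alpha,\beta)$.

For given $\xi$ and $I$, the remaining equations are triangular: signals descend a tree, cross one coupling node, and ascend a tree. Thus $x=\mathsf N\mathsf y$ with $\mathsf N$ symmetric, where $\mathsf y$ collects the inputs $-\Theta\alpha$, $\Theta\beta$, $\sigma\ell I$ and $e$. Put
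\[
\Phi(\xi,I)=\tfrac12\la\mathsf y,\mathsf N\mathsf y\ra+\tfrac12\sum_{i\ne*}\la I_i,\cT_iI_i\ra+\tfrac12\mathcal E(I_*).
\]
The equations on the root cables say that
\begin{equation}\label{eq:stat}
\partial_\xi\big(\la\alpha,\beta\ra+\Phi\big)=0 .
\end{equation}
For $i\ne*$, the derivative $\partial_{I_i}\Phi$ is the total source of the component and its ports,
\begin{equation}\label{eq:true}
\hat\jmath_i=(1+\cT_i\Gamma)\sP^*x+\cT_iI_i .
\end{equation}

A variable $\alpha$ or $\beta$ reaches the bottom of its tree multiplied by $\pm c^q\Theta^{2q+1}$. After interleaving, this weight is comparable to $\Lambda_{A_0}$, up to constants depending on $m$, where
\begin{equation}\label{eq:A0}
A_0=(2q+1)a/\sqrt m\longrightarrow0\qquad\text{as }m\to\infty .
\end{equation}
This gain is the reason for using many trees. Put $\theta=\Lambda_{A_0}\xi$. For free $I$ we obtain
\begin{equation}\label{eq:Phi}
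\Phi=X(\theta,\ell I)+F_X(\theta,\sK I),\qquad F_X(\theta,h)=\la\theta,Y_1h\ra+\tfrac12\la h,Y_2h\ra .
\end{equation}

Here $X$ comes from the coupling nodes. It can be any quadratic form of range $1$ whose $\theta\theta$-blocks have norm at most $c(m)$ and whose other blocks have norm at most $c(m,N,\sigma)$. We call such forms \emph{programmable}.

The form $F_X$ collects all terms containing an error. In its mixed terms, $\xi$ has either descended a whole tree or meets the factor $\Theta^{2q+1}$ in $e$. So it enters only through $\theta$. Also, $\ell I$ is a bounded function of $\sK^nI$ for free $I$. The blocks of $Y_1,Y_2$ that involve no far piece have absolute range and norm $\mathcal O(\sqrt{\delta_1})$. The others have a finite range, depending only on the layout, and norm $\mathcal O(\sqrt{\delta_2})$. They depend affinely on $X$, with Lipschitz constants of the same orders.

From now on $\Phi$ is defined by \eqref{eq:Phi} for all $I\in\mathcal I$. At a free $I$, this leaves the pairing of $\partial_{I_i}\Phi$ with $\cF(U_i^+)$ unchanged for $i\ne*$.

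\medskip\noindent\emph{Step 4: the form to be programmed.}
Split the coordinates of $\alpha_Q$ and $\beta_Q$ into five residue classes. Two hold $\alpha_1,\beta_1$, which have a near part and a far part. One holds $\alpha_2,\beta_2$. We call these the \emph{main} variables. The last two classes are reserved for Step 5.

Using the classes of $\sK$ and $\sK_2$, factor cell by cell
\[
\sK=H\sE^*,\qquad \sK_2Z=\sE_2Z'.
\]
On the near part, $\sE^*=\lambda\Lambda_AK^0$ and $H=\lambda^{-1}W\Lambda_A$. The far part has the same form with $\lambda'$ and $A'$. Similarly, $\sE_2=\lambda K_2^0\Lambda_A$ and $Z'=\lambda^{-1}\Lambda_AW_2Z$. The operators $W,W_2$ are contractions. The norms of $K_2^0$ and of the near part of $K^0$ have absolute bounds.

Let $\iota:\mathcal I\to L^2(G)$ add the entries of a tuple. Let $\Delta$ be the diagonal operator on $\mathcal I$ with entries $\Gamma$ for $i\ne*$. Its entry at $*$ is $\Gamma_{1+T}$ in case (a) and $0$ in case (b). For the main variables $\alpha=(\alpha_1,\alpha_2)$ define
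\begin{gather*}
f(\alpha)=\iota\sE\alpha_1+\sE_2\alpha_2,\qquad \mathcal R\alpha=Z'f(\alpha),\\
b(\alpha)=\mathcal Bf(\alpha),\qquad J(\alpha)=\sE\alpha_1-\ell^*\mathcal Sf(\alpha)\in\mathcal I .
\end{gather*}
By \eqref{eq:sweep}, the $T$-source of $b(\alpha)$ is
\begin{equation}\label{eq:g}
g(\alpha)=\iota J(\alpha)+\sE_2(\alpha_2-\mathcal R\alpha).
\end{equation}
By \eqref{eq:recip}, the form
\[
\mathsf C(\alpha',\alpha)=\la g(\alpha'),b(\alpha)\ra-\la J(\alpha'),\Delta J(\alpha)\ra
\]
is symmetric. We want the coupling nodes to produce
\begin{equation}\label{eq:want}
\Psi_X=-\la\mathcal R\alpha,\beta_2\ra-\la\mathcal Sf(\alpha),\ell I\ra-\tfrac12\mathsf C(\alpha,\alpha)-F_X(\theta,H\beta_1).
\end{equation}
The first three terms will make $H\beta_1$ equal to $\sK I$. The last term then cancels the error in \eqref{eq:Phi}.

If $A,A'\ge3A_0$, each main variable multiplied by its weight $\Lambda_A$ or $\Lambda_{A'}$ is a bounded function of $\theta$. So $\Psi_X$ is a sum of boundedly many terms of two types. In both, $\zeta$ is a main variable and $\mathsf t=(\theta,\ell I)$.
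\begin{itemize}
\item[(I)] $\la\Lambda_A\zeta,Y\mathsf t\ra$, with $Y$ of absolute range. For the term with $\mathcal R$, which does not involve $\ell I$, we have $\|Y\|\le C\delta_0$ with $C$ absolute. For the others, $\|Y\|=\mathcal O(\lambda+\lambda^{-2}\sqrt{\delta_1})$.
\item[(II)] $\la\Lambda_{A'}\zeta,Y\mathsf t\ra$, with $\zeta$ a far variable. Here $Y$ has a finite range depending only on the layout, and $\|Y\|=\mathcal O(\lambda'+\lambda'^{-2}\sqrt{\delta_2})$.
\end{itemize}
The implied constants depend only on parameters that precede $\lambda$, respectively $\lambda'$, in \eqref{eq:order}.

\medskip\noindent\emph{Step 5: programming.}
We reduce a term of range $n$ to range $1$ by relaying $\zeta$. For each block $Y_{QQ'}$ choose a path $Q=Q_0,\dots,Q_n=Q'$, in which repetitions are allowed. In $Q_j$, $1\le j\le n$, reserve an arithmetic progression of coordinates, holding $\alpha^j,\beta^j\in\ell^2$. Each cell needs at most $C(n)$ progressions. So with $\Lambda=\Lambda_{C(n)A_0}$, the vectors $\Lambda\alpha^j$, $\Lambda\beta^j$ and $\Lambda\zeta$ are bounded functions of $\theta$.

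Put $\alpha^0=\zeta_Q$. For type (I) consider
\begin{equation}\label{eq:relay}
-c'\sum_{j=1}^n\la\Lambda\alpha^{j-1},\Lambda\beta^j\ra+\big\la\Lambda_A(c'\Lambda^2)^{-n}\alpha^n,Y_{QQ'}\mathsf t_{Q'}\big\ra ,
\end{equation}
and for type (II) use $A'$ in place of $A$. Add the pairings $\la\alpha^j,\beta^j\ra$ present in \eqref{eq:stat}. Stationarity in the relay variables then gives $\alpha^j=(c'\Lambda^2)^j\zeta_Q$ and $\|\beta^j\|\le c'^{-n}\|Y_{QQ'}\mathsf t_{Q'}\|$. The stationary value is the desired term.

The sum of all forms \eqref{eq:relay} is programmable if, for each type, $c'=c'(n,m)$ is small, $\|Y\|$ is small enough, and $A$ (respectively $A'$) is at least $(2n+1)C(n)A_0$. For type (I) the range $n$ is absolute. By \eqref{eq:A0} we can fix $m$, and then $\delta_0$, $\lambda$ and $\delta_1$. For type (II) the range is fixed by the layout. We make $A'$ large by the choice of $r'$, and then fix $\lambda'$ and $\delta_2$. This is the order \eqref{eq:order}.

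We have assigned to each programmable $X$ a programmable form that produces $\Psi_X$. The assignment is affine. For small $\delta_1,\delta_2$ it is a contraction in the supremum norm of the blocks. Let $X$ be its fixed point. This determines all nodes \eqref{eq:node}, and hence a law $M'$ of the required form.

\medskip\noindent\emph{Step 6: $M'$ replaces $1+T$.}
Let $p\in L^2(G)$ have $T$-source zero in $G$. For any value of the main variable $\alpha$ put
\begin{equation}\label{eq:ansatz}
V=p+b(\alpha),\quad I=\iota^*V-\Delta J(\alpha),\quad \beta_1=\sE^*I,\quad\beta_2=\sE_2^*V .
\end{equation}
Then $H\beta_1=\sK I$. Reciprocity gives $\la g(\alpha'),p\ra=0$ for all $\alpha'$. Using \eqref{eq:g} to expand $\la g(\alpha'),V\ra$, we find
\begin{equation}\label{eq:ident}
\la\alpha',\beta\ra-\la\mathcal R\alpha',\beta_2\ra-\la\mathcal Sf(\alpha'),\ell I\ra-\mathsf C(\alpha',\alpha)=0 .
\end{equation}

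For the moment regard the first argument $\theta$ of $F_X$, in both \eqref{eq:Phi} and \eqref{eq:want}, as an independent parameter. Solve
\begin{equation}\label{eq:alpha}
\alpha_1=H^*\partial_hF_X(\theta,H\beta_1),\qquad\alpha_2=\mathcal R\alpha ,
\end{equation}
with $\beta_1$ given by \eqref{eq:ansatz}. For small $\delta_0,\lambda',\delta_1,\delta_2$ this is a contraction in $\bigoplus_Q\ell^2$. Give the relay variables their stationary values. The resulting $\xi$ depends on $\theta$ only through $Y_1$, and so with a small Lipschitz constant. A second contraction therefore gives a solution with $\theta=\Lambda_{A_0}\xi$.

This $\xi$ satisfies \eqref{eq:stat}. Indeed, the derivatives through the first argument of $F_X$ in \eqref{eq:Phi} and \eqref{eq:want} cancel, because $H\beta_1=\sK I$. The remaining derivative in the main variable $\alpha$ vanishes by \eqref{eq:ident}, and that in $\beta$ by \eqref{eq:alpha}. Those in the relay variables vanish by construction. Moreover,
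\[
j:=\partial_I\Phi=-\ell^*\mathcal Sf(\alpha)+\sE H^*\partial_hF_X=J(\alpha).
\]
By \eqref{eq:g} and \eqref{eq:alpha}, the field $V-p$ has $T$-source $\iota j$ in $\R^3$.

We next check that $I$ is free. In $G$ the source of $V$ is $\sum_{i\ne*}j_i+(j_*+TV)$.

In case (b) we have $I_*=V$ and $j_*=-TV$, so the last bracket vanishes. In case (a) the bracket is supported in $U_*^+$. Write $j_*=(1-T\Gamma)j_0$, where $j_0$ is the derivative of $\frac12\mathcal E$ with respect to $\hat I$. Then $\Gamma_{1+T}j_*=\Gamma j_0$ and $I_*=V-\Gamma j_0$. It follows that
\begin{equation}\label{eq:core}
j_*+TV=j_0+TI_*=j_0+\cT_{1+T}\hat I,\qquad \hat I=V-\Gamma(j_*+TV).
\end{equation}
So $\hat I$ is free in $U_*^+$. In both cases $I_i=V-\Gamma j_i$ is free in $U_i^+$ for $i\ne*$, because the neighbourhoods of the components are disjoint.

Hence \eqref{eq:ports} and the node relations hold. By Step 3, $j_i$ and the true source $\hat\jmath_i$ of \eqref{eq:true} have the same pairing with $\cF(U_i^+)$. In case (a), by \eqref{eq:core}, the same is true of $j_*+TV$ and $\hat\jmath_*:=\cT_*\hat I$. Let $d_i$ be the true source minus the corresponding one of these sources. By the symmetry of $\Gamma$, the field $\Gamma d_i$ vanishes outside $\overline{U_i^+}$. Put
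\[
V'=V+\sum_i\Gamma d_i ,
\]
where the sum is over the components. It converges in $L^2(G)$, because the supports are disjoint and the bounds are uniform.

On $U_i^+$, the field $V'$ is the incident field plus $\Gamma\hat\jmath_i$. It is therefore the total field of that component with port sources $\sP^*x$, and its readings are $y+\mathsf Gx$. By \eqref{eq:node}, $\sum_i\hat\jmath_i=(M'-1)V'$. Consequently $V'-p$ has source $(M'-1)V'-Tp$ in $\R^3$, which is \eqref{eq:replace}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:local}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $s\le s_0$ with $s<1/10$. The ball of an $s$-node and its ports form an admissible pair. Since $s_0$ does not depend on the pair, Lemma \ref{lem:step} applies to this pair with the same $s$. By scaling, one constant serves all $s$-nodes for which $\omega$ times the radius is small enough.

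Apply Lemma \ref{lem:step} once to $1+T$ in $G$. Then apply it repeatedly to all the nodes, using Lemma \ref{lem:apriori} to sum the corrections. We obtain laws $M_n$ that replace $1+T$ and have a common constant $K$. They are regular media outside decreasing sets $Z_n$ with $|Z_n|\le2^{-n}|G|$, and $M_{n+1}=M_n$ outside $Z_n$. So they define a regular medium $M$, with constant $K$, almost everywhere in $G$.

Let $V$ be a solution for $1+T$, and let $V_n$ be given by \eqref{eq:replace} for $M_n$. By Lemma \ref{lem:apriori}, a subsequence satisfies $V_n\rightharpoonup V'$ and $M_nV_n\rightharpoonup F$ in $L^2(G)$. Outside $Z_l$ we have $M_nV_n=MV_n$ for all $n\ge l$. Hence $F=MV'$ almost everywhere, and \eqref{eq:replace} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct a nonlocal cloak for $\omega\le1$. Write $B_r=B(0,r)$. For small $\rho$ put
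\[
G=\{\rho<|x|<4\},\quad O_1=\{2\rho\le|x|\le3\rho\},\quad O_2=\{2\le|x|\le3\}.
\]
This pair is admissible. A field $p\in\cF(B_3)$ has the potentials
\[
u(x)=\int_0^1x\cdot p(tx)\,dt,\qquad A(x)=\int_0^1t\,p(tx)\wedge x\,dt ,
\]
for which $p=\nabla u+wA$ and $\curl A=p$. Let $\chi$ equal $1$ on $B_{2\rho}$, be supported in $B_{3\rho}$, and satisfy $|\nabla\chi|\le C/\rho$. By \eqref{eq:cut}, the field
\[
V_p=(1-\chi)p-u\nabla\chi
\]
has source $\Sigma p:=\Sigma_\chi(u,A)\in L^2(O_1)$, and $\|\Sigma p\|\le C\rho^{3/2}\|p\|_{B_1}$. By Lemma \ref{lem:width}(i), $\Sigma$ has an absolute class with constant $C\rho^{3/2}$.

Green's representation gives $\|p\|_{B_3}\le C\|p\|_{O_2}$. So restriction to $O_2$ has a bounded left inverse $L:L^2(O_2)\to\cF(B_3)$. Let $Pp=V_p|_O$, so that $LP=1$. By \eqref{eq:recip}, applied to the compactly supported fields $V_p-p$, the operator $\Sigma^*P$ is symmetric. Hence
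\[
T=\Sigma L+L^*\Sigma^*-L^*(\Sigma^*P)L
\]
is symmetric on $L^2(O)$, and $TV_p=\Sigma p$. Thus $V_p$ solves \eqref{eq:V} for the law $1+T$. Moreover $s_k(T)\le C\rho^{3/2}e^{-c_0\sqrt k}$, with $C$ and $c_0$ independent of $\rho$ and $\omega$.

The number $\eta$ in Theorem \ref{thm:local} does not depend on $(G,O)$. We may therefore fix $\rho$ so that $T$ is of kind (b). For every small $\omega$ we obtain a regular medium in $G$ such that each entire free $p$ has a corresponding solution in $\R^3$ that equals $p$ outside $B_4$ and vanishes in $B_\rho$.

Now let $\omega$ be arbitrary, and let $\Omega$ be centred at the origin. Take the medium just constructed for the frequency $\delta\omega$, with $\delta$ small, and dilate it by the factor $\delta$. It then works at the frequency $\omega$ and lies in $B_{4\delta}\Subset\Omega$. Push it forward by a radial bi-Lipschitz map that is the identity outside $\Omega$ and maps $B_{\rho\delta}$ onto a ball containing $\overline D$. The result is regular. Treating real and imaginary parts separately, we obtain (i).

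For (ii), let $(E,H)$ be any solution of \eqref{eq:maxwell}. Let $(E',H')$ be the field from (i) for an incident plane wave. Since $M$ is symmetric, $E\wedge H'-E'\wedge H$ is divergence free outside $\overline D$. It vanishes near $\overline D$, so its flux through a large sphere is zero. The incident part $(E^i,H^i)$ contributes nothing to this flux. The contribution of the scattered part is a nonzero multiple of the component of $A_\infty$ selected by the direction and polarization of the plane wave \cite[Chapter 6]{CK}. Hence $A_\infty\equiv0$. By Rellich's lemma, the scattered field vanishes outside $\Omega$.
\end{proof}

\end{document}
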